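# Iwasawa's μ-invariant vanishes at 2 and 3 for abelian extensions of imaginary quadratic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Iwasawa's conjecture $\mu=0$ for the cyclotomic $\mathbb Z_2$- and $\mathbb Z_3$-extensions of every finite abelian extension of an imaginary quadratic field. For every prime $p$, we prove that the $\mu$-invariant of the $\mathbb Z_p^2$-extension of such a field vanishes. This completes the equivariant Tamagawa number conjecture at $s=0$ for these extensions. We also prove Greenberg's $\mu=0$ conjecture at $p=3$ for elliptic curves over $\mathbb Q$ with irreducible $3$-torsion.

## 1. Introduction

For a $\mathbb Z_p^d$-extension $\mathcal F$ of a number field $F$, let $Y$ be the Galois group of the maximal unramified abelian pro-$p$ extension of $\mathcal F$. We write $\mu(\mathcal F/F)=0$ if $Y/pY$ is torsion over $\mathbb F_p[[\mathrm{Gal}(\mathcal F/F)]]$. Iwasawa conjectured that this always holds for the cyclotomic $\mathbb Z_p$-extension $F_{\rm cyc}$. We denote that assertion by $\mu_p(F)=0$.

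Throughout, $K$ is an imaginary quadratic field and $K_\infty$ is its $\mathbb Z_p^2$-extension.

### Previous results

* Ferrero and Washington [FW] proved $\mu_p(F)=0$ for $F$ abelian over $\mathbb Q$. The property passes to Galois $p$-extensions of totally imaginary fields [Iw]. For general abelian extensions of $K$, it was to my knowledge not known for any $p$.
* For $p$ split in $K$, Gillard [Gi], Schneps [Sc] and Oukhaba–Viguié [OV] treated the non-cyclotomic $\mathbb Z_p$-extension ramified at one prime above $p$. This gives $\mu(FK_\infty/F)=0$ for split $p$. For non-split $p$, such vanishing is a hypothesis in Johnson-Leung–Kings [JK] and Bullach–Hofer [BH].
* Bullach and Burns [BB] bypassed that hypothesis, without proving it. They obtained the $p$-part of the equivariant Tamagawa number conjecture for abelian $F/K$ when $p>3$.
* Greenberg's conjecture [Gr, Conj. 1.11] on Selmer groups is treated for reducible $E[p]$ by Greenberg–Vatsal [GV] and Lin–Yin [LY]. The latter leave the irreducible case open. Kim–Sun [KS], and Kwon [Kw] for Bianchi forms, have results on the vanishing of the analytic $\mu$-invariant on some Teichmüller branch.

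### New results

In Theorems A and B, $F/K$ is a finite Galois extension whose group is abelian or, more generally, has a $p$-group as its commutator subgroup.

**Theorem A.** *If $p\in\{2,3\}$, then $\mu_p(F')=0$ for every subfield $F'$ of $F$.*

There is no condition on the class number of $K$, on $[F:K]$, or on the splitting of $p$. Taking $K=\mathbb Q(\sqrt{\mathrm{disc}\,F'})$, we get $\mu_2(F')=0$ for every cubic or quartic field $F'$ of negative discriminant.

**Theorem B.** *For every prime $p$, $\mu(FK_\infty/F)=0$.*

For abelian $F/K$, Bullach and Hofer prove the $p$-part of the equivariant Tamagawa number conjecture at $s=0$ if $p$ splits in $K$, and for non-split $p$ if this $\mu$-invariant vanishes [BH, Thm. B and §6]. Hence:

**Corollary.** *The equivariant Tamagawa number conjecture for $(h^0(\operatorname{Spec}F),\mathbb Z[\mathrm{Gal}(F/K)])$ holds for every finite abelian extension $F/K$.*

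The new cases are the $2$- and $3$-parts.

**Theorem C.** *Let $E/\mathbb Q$ be an elliptic curve with good ordinary or multiplicative reduction at $3$ and with $E[3]$ irreducible. Then the $3$-adic $L$-function of $E$ and the dual of $\mathrm{Sel}_{3^\infty}(E/\mathbb Q_{\rm cyc})$ both have $\mu$-invariant zero.*

I do not prove the analogues of Theorems A and C for $p\ge5$. The proofs use the equality $\mathbb Q_{\rm cyc}=\mathbb Q(\mu_{p^\infty})^+$, which holds only for $p\le3$.

### Method

The starting point is the idea behind Kriz's work on $p$-converse theorems [Kr]. Even at a non-split prime, the local image of an elliptic unit is the expansion of a global object, a theta function or a modular form. After $p$-depletion, this global origin gives integral control of the explicit reciprocity law. We use this principle to show that elliptic units are nonzero modulo $p$. No result of [Kr] is used. Its appendix proves a cyclotomic $\mu=0$ statement for fields abelian over $\mathbb Q$, by reduction to [FW].

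For Theorem A, we pair the elliptic unit with local points near a cusp of a modular curve. Such points are familiar from Honda theory; compare [Ko, KN]. The pairings are the modular symbols, with $p$-power denominators, of a $p$-depleted CM form. Lemma 3.1 shows that these symbols detect all of homology. The idea of generating homology by such symbols is due to Kim and Sun [KS].

For Theorem B, we adapt the pole argument of Sinnott [Si], Gillard and Schneps so that it also applies to supersingular reduction.

## 2. Reduction to the indivisibility of elliptic units

Fix $K\subset\overline{\mathbb Q}\subset\mathbb C$ and an embedding $\overline{\mathbb Q}\to\overline{\mathbb Q}_p$. Let $\mathcal K$ be $K_{\rm cyc}$ or $K_\infty$, and put $\Gamma=\mathrm{Gal}(\mathcal K/K)$. Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbb Q_p$, with uniformizer $\varpi$ and residue field $k$. We enlarge $\mathcal O$ when needed. Put $\Lambda=\mathcal O[[\Gamma]]$ and $\bar\Lambda=k[[\Gamma]]$.

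### 2.1. A cohomological formulation

Let $S$ be a finite set of primes of $K$ containing those above $p$. For a $G_K$-module $W$ unramified outside $S$, put
$$\mathbf H^i(W)=\varprojlim_{K'}H^i(O_{K'}[1/S],W),$$
where $K'$ runs over the finite subextensions of $\mathcal K/K$. Since $K$ has no real place, the $p$-cohomological dimension is at most $2$, also for $p=2$.

No finite prime splits completely in $\mathcal K$. Therefore, for a finite $k[G_K]$-module $W$, the limit of the groups $\bigoplus_{w\mid S}H^2(K'_w,W)$ is $\bar\Lambda$-torsion. The same holds for the limit of the groups of divisors supported above $S$, taken modulo $p$.

Call a finite $k[G_K]$-module $W$ **good for $\mathcal K$** if $\mathbf H^2(W)$ is $\bar\Lambda$-torsion for all large $S$. An extension of good modules is good.

**Lemma 2.1.**

(a) *If every character $G_K\to\overline{\mathbb F}_p^\times$ is good for $\mathcal K$, then $\mu(F\mathcal K/F)=0$ for every $F$ as in §1.*

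(b) *A character that extends to $G_{\mathbb Q}$ is good for both $K_{\rm cyc}$ and $K_\infty$.*

*Proof.* For a number field $F'$, Kummer theory gives
$$0\to \mathrm{Cl}_S(F')/p\to H^2(O_{F'}[1/S],\mu_p)\to \mathrm{Br}(O_{F'}[1/S])[p]\to0. \tag{1}$$

(a) For $k$ large, all composition factors of $\mathrm{Ind}_F^K\,k(1)$ are characters, so this module is good. By Shapiro's lemma and (1), $\varprojlim \mathrm{Cl}_S(FK')/p$ is torsion. The primes above $S$ contribute a torsion module, so $\varprojlim\mathrm{Cl}(FK')/p=Y/pY$ is torsion.

(b) Let $F$ be cut out over $K$ by the character $\chi$ and by $\mu_p$. Then $F/\mathbb Q$ is abelian and $p\nmid[F:K]$. So $\chi$ is a direct summand of $\mathrm{Ind}_F^K\,k(1)$.

In the cyclotomic tower over $F$, the outer terms of (1) have bounded order, the first by [FW]. Hence $\mathbf H^2(\chi)$ is finite for $K_{\rm cyc}$. It is also the module of $\mathrm{Gal}(K_\infty/K_{\rm cyc})$-coinvariants of $\mathbf H^2(\chi)$ for $K_\infty$. The latter module therefore cannot have positive rank. ∎

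The property $\mu_p=0$ passes to subfields. Indeed, the norm maps on class groups in the two cyclotomic towers have cokernels of bounded order. So Theorems A and B reduce to showing that each character $\chi$ that does not extend to $G_{\mathbb Q}$ is good.

**Fix such a $\chi$ for the rest of §§2–5.** In particular $\chi\ne1$.

### 2.2. Elliptic units

We follow [Ka, §15]; see also [JK, §3]. Write $\sigma_{\mathfrak b}$ for the arithmetic Artin symbol.

Choose a Hecke character $\psi$ of $K$ with $\psi((\alpha))=\alpha$ for $\alpha\equiv1\pmod{mp^s}$, where $m\ge3$ is an integer prime to $p$ and $s\ge1$. After a twist of finite order, we may assume that
$$\bar\psi(\mathfrak b)\equiv\chi(\sigma_{\mathfrak b})\pmod\varpi\qquad\text{for all }\mathfrak b\text{ prime to }mp,$$
where $\bar\psi$ is the complex conjugate of $\psi$. Let $L\supset K$ be a number field containing the values of $\psi$. Take $\mathcal O$ to be the completion of $O_L$ at the chosen prime $\lambda$. Finally, choose an ideal $\mathfrak a$ prime to $6mp$ with $\chi(\sigma_{\mathfrak a})\neq1$.

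Let $\mathfrak g$ be an ideal divisible by $m$ and prime to $\mathfrak a$. A *CM pair* of modulus $\mathfrak g$ is an elliptic curve $E$ with normalized CM by $O_K$, together with a point whose annihilator is $\mathfrak g$. Each pair has a unique model over the ray class field $K(\mathfrak g)$. The group $\mathrm{Gal}(K(\mathfrak g)/K)$ permutes the isomorphism classes simply transitively.

Let $\theta_E$ be Kato's function with divisor $\mathrm N\mathfrak a\,(0)-E[\mathfrak a]$. It is compatible with isomorphisms and with Galois conjugation. Let $u_{\mathfrak g}$ be the value of $\theta_E^{-1}$ on the pair $(\mathbb C/\mathfrak g,1)$. It is a unit if $\mathfrak g$ has two distinct prime factors. For a prime $\mathfrak q\nmid\mathfrak a$, the norm of $u_{\mathfrak g\mathfrak q}$ to $K(\mathfrak g)$ is $u_{\mathfrak g}$ if $\mathfrak q\mid\mathfrak g$, and $u_{\mathfrak g}^{1-\sigma_{\mathfrak q}^{-1}}$ otherwise.

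Let $\mathsf M(\psi)$ be the rank one motive over $K$, with coefficients in $L$, attached to $\psi$ in [Ka, 15.8]. It is obtained by descent from $h^1(E)\otimes_KL$, so it is a summand of $h^1(B)\otimes L$ for an abelian variety $B/K$. Let $\gamma$ be a basis of its Betti realization. On the $\lambda$-adic realization, $\sigma_{\mathfrak b}\gamma=\psi(\mathfrak b)^{-1}\gamma$. Put
$$T=\mathcal O(1)\otimes\gamma,\qquad\text{so that}\qquad T/\varpi\cong\chi .$$

For $\mathfrak r$ prime to $mp\mathfrak a$, the corestrictions of the classes $(u_{mp^n\mathfrak r})_n\otimes\gamma$ form an Euler system for $T$ [Ru, §II.4 and Ch. VI]. Let $c\in\mathbf H^1(T)$ be its class along $\mathcal K$, with $\mathfrak r=1$. Let $\bar c$ be the image of $c$ in $\mathbf H^1(T/\varpi)$.

**Lemma 2.2.** *If $\bar c\ne0$, then $\chi$ is good for $\mathcal K$.*

*Proof.* We use Rubin's theorem [Ru, Thm. II.3.3], which has no restriction on $p$. Let $\mathcal X$ be the Pontryagin dual of the Selmer group of $\mathrm{Hom}(T,\mu_{p^\infty})$ over $\mathcal K$, with the strict condition above $p$. The theorem says that $\mathrm{char}_\Lambda\mathcal X$ divides $\phi(c)$ for every $\phi\in\mathrm{Hom}_\Lambda(\mathbf H^1(T),\Lambda)$. Here a non-torsion module has characteristic ideal $0$. The hypothesis on $T$ holds with $\tau=1$, because $T$ has rank one. The hypothesis on $\mathcal K/K$ holds because $K$ is imaginary quadratic.

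The Iwasawa cohomology complex of $T$ is perfect. In degree $i$, a minimal free representative has rank $\dim_kH^i(O_K[1/S],\chi)$. Since $\chi\ne1$, it has the form $\Lambda^a\to\Lambda^b$, in degrees $1$ and $2$. Thus $\mathbf H^1(T)\subset\Lambda^a$ and $\mathbf H^1(T/\varpi)\subset\bar\Lambda^a$.

If $\bar c\neq0$, some coordinate of $c$ is prime to $\varpi$. By Rubin's theorem, the localization $\mathcal X_{(\varpi)}$ vanishes.

By Poitou–Tate duality, the kernel of
$$\mathbf H^2(T)\to\varprojlim\bigoplus_{w\mid S}H^2(K'_w,T)$$
is a quotient of $\mathcal X$. The target also vanishes at $(\varpi)$. Hence $\mathbf H^2(T)_{(\varpi)}=0$, and $\mathbf H^2(\chi)=\mathbf H^2(T)/\varpi$ is torsion. ∎

## 3. A connectedness lemma for cusps

We use a theorem of Vaserstein [Va], with the correction by Liehl [Li]. Let $R=\mathbb Z[1/p]$ and let $N\ge1$ be prime to $p$. Then the matrices
$$\begin{pmatrix}1&b\\0&1\end{pmatrix},\quad\begin{pmatrix}1&0\\Nb&1\end{pmatrix}\qquad(b\in R) \tag{2}$$
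generate the group of all matrices in $\mathrm{SL}_2(R)$ that are upper unipotent modulo $N$.

**Lemma 3.1.** *Let $p$ be any prime and $M\ge1$ any integer. Let $\sim$ be a $\Gamma_0(M)$-invariant equivalence relation on $\mathbb P^1(\mathbb Q)$ for which all elements of $\mathbb Z[1/p]$ are equivalent. Then $\delta0\sim0$ for all $\delta\in\Gamma_1(M)$.*

*Proof.* Write $M=Np^e$ with $p\nmid N$. Let $G\subset\mathrm{SL}_2(R)$ be the group of matrices that are upper triangular modulo $N$. Let
$$U=\{x\in\mathbb P^1(\mathbb Q_p):|x|_p\ge p^e\},$$
an open neighbourhood of $\infty$. We claim that for each $g\in G$, the subset $gR$ of $\mathbb P^1(\mathbb Q)$ lies in a single class.

*Case 1: $g\infty\in U$.* The reduced denominator of $g\infty$ is divisible by $N$ and by $p^e$. So $g\infty=\delta\infty$ for some $\delta\in\Gamma_0(M)$. The matrix $\delta^{-1}g\in\mathrm{SL}_2(R)$ is upper triangular and therefore preserves $R$. Hence $gR=\delta R$ lies in a single class.

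*Case 2: $g0\in U$.* Let $0\ne b\in R$. There are infinitely many powers $v=p^j$, $j>0$, with $v^2\equiv1\pmod{NbR}$. For these,
$$t=\begin{pmatrix}v&0\\(v-v^{-1})/b&v^{-1}\end{pmatrix}\in G,\qquad t0=0,\quad tb=b,\quad t\infty=\frac{v^2b}{v^2-1}.$$
As $j\to\infty$, the point $t\infty$ tends $p$-adically to $0$. So $gt\infty\in U$ for large $j$. Case 1 then gives $g0=gt0\sim gtb=gb$.

*General case.* Since $R$ is dense in $\mathbb P^1(\mathbb Q_p)$, there is $b\in R$ with $gb\in U$. Replacing $g$ by $g\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ does not change $gR$, and reduces us to Case 2. This proves the claim.

If $n$ is one of the matrices (2), then $n0\in R$. So $gn0\sim g0$ for all $g\in G$. By induction on word length, $g0\sim0$ for all $g$ in the group generated by (2). That group contains $\Gamma_1(M)$. ∎

## 4. Proof of Theorem A

In this section $p\in\{2,3\}$ and $\mathcal K=K_{\rm cyc}$. By §2, it suffices to prove that $\bar c\ne0$.

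### 4.1. The reciprocity law

The element $\mathrm N\mathfrak a-\psi(\mathfrak a)\sigma_{\mathfrak a}=\psi(\mathfrak a)(\bar\psi(\mathfrak a)-\sigma_{\mathfrak a})$ is a unit of $\Lambda$, by the choice of $\mathfrak a$. Put
$$z=(\mathrm N\mathfrak a-\psi(\mathfrak a)\sigma_{\mathfrak a})^{-1}c\in\mathbf H^1(T).$$
This is the image of Kato's element $z_{p^\infty\mathfrak f}\otimes\gamma$ for $\mathfrak f=(mp^s)$.

Let $S(\psi)=\mathrm{Fil}^1\mathsf M(\psi)_{\rm dR}$, and let $\mathrm{per}$ be the period map to $\mathbb C\gamma$. Kato's explicit reciprocity law [Ka, Prop. 15.9] holds for every $p$. It states that for each finite $K'/K$ inside $\mathcal K$, the element $\exp^*z_{K'}$ lies in $S(\psi)\otimes_KK'$, and
$$\mathrm{per}(\sigma\exp^*z_{K'})=\Big(\sum_{\substack{(\mathfrak b,mp)=1\\ \sigma_{\mathfrak b}=\sigma}}\frac{\bar\psi(\mathfrak b)}{\mathrm N\mathfrak b^{\,\nu}}\Big)_{\nu=1}\cdot\gamma\qquad(\sigma\in\mathrm{Gal}(K'/K)). \tag{3}$$
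The value at $\nu=1$ is taken by analytic continuation. Kato states the Fourier transform of (3) in $\sigma$.

### 4.2. Realization on a modular curve

Consider the $p$-depleted CM form
$$h=\sum_{(\mathfrak b,mp)=1}\bar\psi(\mathfrak b)\,q^{\mathrm N\mathfrak b}=\sum_{n\ge1}a_nq^n .$$
It has $a_1=1$, $a_n\in O_L$, and $a_n=0$ for $p\mid n$. By [Sh], it is a cusp form of weight $2$ on $\Gamma_0(M)$ with some character $\varepsilon$, where $M=|\mathrm{disc}\,K|\,m^2p^{2s}$. Its Euler product shows that it is an eigenform for all the Hecke operators $T_n$ of level $M$.

Let $X/\mathbb Q$ be the model of $X_1(M)$ that classifies embeddings of $\mu_M$, and let $J$ be its Jacobian. We use two standard facts [DI, §§9.3, 12.3].

* The curve $X$ has a smooth, not necessarily proper, model over $\mathbb Z$. The cusp $\infty$ is a section of this model, with formal completion $\mathrm{Spf}\,\mathbb Z[[q]]$.
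* Complex conjugation on $X(\mathbb C)$ is the involution $\iota$ induced by $\tau\mapsto-\bar\tau$.

Put $\omega=h\,dq/q\in H^0(X,\Omega^1)\otimes L$.

The common kernel of the operators $T_n-a_n$ on $h^1(J)\otimes L$ is a motive $\mathsf M_h$ of rank two, whose $\mathrm{Fil}^1$ is spanned by $\omega$. For this model of $X$, the Eichler–Shimura relation says that geometric Frobenius at $\ell\nmid M$ has characteristic polynomial $t^2-\bar a_\ell t+\bar\varepsilon(\ell)\ell$ on $\mathsf M_h$.

Now $\bar a_\ell=\sum_{\mathrm N\mathfrak b=\ell}\psi(\mathfrak b)$. So the $\lambda$-adic realization of $\mathsf M_h$ is induced from that of $\mathsf M(\psi)$. Faltings' theorem on homomorphisms of abelian varieties [Fa] therefore gives an embedding of motives over $K$
$$\mathsf M(\psi)\hookrightarrow\mathsf M_h\subset h^1(J)\otimes L .$$

We use it to regard $\gamma$ as an element of $H^1(X(\mathbb C),L)$. Rescaling $\gamma$ rescales $T$ and $c$ together. So we may assume that
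$$\gamma\in H^1(X(\mathbb C),\mathcal O),\qquad\gamma\notin\varpi H^1(X(\mathbb C),\mathcal O). \tag{4}$$
The class $\gamma$ has Hodge type $(1,0)$. Hence $[\omega]=\Omega\gamma$ in $H^1(X(\mathbb C),\mathbb C)$ for some $\Omega\in\mathbb C^\times$.

Write $\exp^*z_{K'}=x\,\omega$, where $x$ lies in the direct factor $L\otimes_KK'$ of $L\otimes_{\mathbb Q}K'$. By (3), for every $y\in K'$,
$$\mathrm{Tr}_{(L\otimes K')/L}(xy)=\frac1\Omega\Big(\sum_{(\mathfrak b,mp)=1}\frac{\bar\psi(\mathfrak b)\,\sigma_{\mathfrak b}(y)}{\mathrm N\mathfrak b^{\,\nu}}\Big)_{\nu=1}. \tag{5}$$

### 4.3. Integrality from points near the cusp

**Lemma 4.1.** *Suppose that $\bar c=0$. If $y\in O_{K'}$ lies in every prime above $p$, then the number (5) lies in $\varpi\mathcal O$.*

*Proof.* Let $w\mid p$ be a prime of $K'$, and let $\mathfrak m_w$ be the maximal ideal in the ring of integers of $K'_w$. For $t\in\mathfrak m_w$, setting $q=t$ gives a point of $X(K'_w)$. Subtracting $\infty$ gives a point $Q(t)\in J(K'_w)$.

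By the Néron mapping property, $X\to J$ extends to a map from the smooth model to the Néron model over $\mathbb Z_p$. It sends $\mathrm{Spf}\,\mathbb Z_p[[q]]$ to the formal group. The logarithm of $Q(t)$ is therefore computed by termwise integration:
$$\log_\omega Q(t)=\sum_{p\nmid n}\frac{a_n}{n}\otimes t^n\ \in\ \mathcal O\otimes_{\mathbb Z_p}\mathfrak m_w .$$
This element is congruent to $1\otimes t$ modulo $\mathcal O\otimes t\,\mathfrak m_w$. By successive approximation, the elements $\log_\omega Q(t)$ generate the finitely generated $\mathcal O$-module $\mathcal O\otimes\mathfrak m_w$.

By (4), $T$ is a submodule of $H^1_{\text{ét}}(X_{\overline{\mathbb Q}},\mathcal O)(1)=\mathrm{Hom}(T_pJ,\mathcal O(1))$. So the local Tate pairing of $H^1(K'_w,T)$ with the Kummer image of $J(K'_w)$ takes values in $\mathcal O$. Since $\bar c=0$, the class $z_{K'}$ is divisible by $\varpi$. Its pairing with $Q(t)$ thus lies in $\varpi\mathcal O$.

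By the defining adjunction of $\exp^*$ and [BK, Ex. 3.11], this pairing equals
$$\pm\mathrm{Tr}_{(L_\lambda\otimes K'_w)/L_\lambda}\big(x\cdot\log_\omega Q(t)\big).$$
By $\mathcal O$-linearity, the local trace of $xy$ lies in $\varpi\mathcal O$ for every $y\in\mathfrak m_w$. Summing over $w\mid p$ proves the lemma. ∎

### 4.4. Conclusion

Suppose that $\bar c=0$. For $r\in\mathbb P^1(\mathbb Q)$, put
$$\Pi(r)=\frac1\Omega\Big(\int_{i\infty}^{r}\omega+\int_{i\infty}^{-r}\omega\Big).$$
Define $r\sim r'$ to mean $\Pi(r)-\Pi(r')\in L\cap\varpi\mathcal O$.

This relation is $\Gamma_0(M)$-invariant. Indeed, let $\delta\in\Gamma_0(M)$ have lower right entry $d$. Then $-\delta r=\delta'(-r)$, where $\delta'$ is obtained by changing the signs of the off-diagonal entries. Both $\delta$ and $\delta'$ multiply $\omega$ by the root of unity $\varepsilon(d)\in L$. Hence
$$\Pi(\delta r)-\Pi(\delta r')=\varepsilon(d)\big(\Pi(r)-\Pi(r')\big).$$

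Let $r\in\mathbb Z[1/p]$ and $y=e^{2\pi ir}+e^{-2\pi ir}-2$. **Because $p\le3$**, the field $K'=K(y)$ lies in $K_{\rm cyc}$. The element $y$ lies in every prime above $p$. The right side of (5) is
$$\frac1\Omega\Big(\sum_n\frac{a_n(e^{2\pi inr}+e^{-2\pi inr}-2)}{n^\nu}\Big)_{\nu=1}=\Pi(r)-\Pi(0).$$
Lemma 4.1 gives $r\sim0$. By Lemma 3.1, $\delta0\sim0$ for all $\delta\in\Gamma_1(M)$.

The paths $C_\delta$ from $0$ to $\delta0$, for $\delta\in\Gamma_1(M)$, represent every class in $H_1(X(\mathbb C),\mathbb Z)$. Moreover,
$$\Pi(\delta0)-\Pi(0)=\langle\gamma,\,C_\delta+\iota C_\delta\rangle .$$
Therefore $\iota^*\gamma\equiv-\gamma\pmod\varpi$.

By (4), the reduction of $\gamma$ spans a line in $H^1_{\text{ét}}(X_{\overline{\mathbb Q}},k)$. This line is stable under $G_K$, and we have just shown that it is stable under complex conjugation. So it is stable under $G_{\mathbb Q}$. Its Tate twist extends $\chi$ to $G_{\mathbb Q}$, contrary to our choice of $\chi$.

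Thus $\bar c\ne0$. Every character is good for $K_{\rm cyc}$, and Theorem A follows. ∎

## 5. Proof of Theorem B

Now $p$ is arbitrary and $\mathcal K=K_\infty$. We suppose that $\bar c=0$ and derive a contradiction.

Let $\mathfrak p$ be the prime of $K$ below $\lambda$. Put $\mathfrak n=m\bar{\mathfrak p}^s$ if $p$ splits, and $\mathfrak n=(m)$ otherwise. Let $F_n=K(\mathfrak n\mathfrak p^n)$, and let $\Delta$ be the torsion subgroup of $\mathrm{Gal}(\bigcup F_n/K)$. It is finite, and its fixed field lies in $K_\infty$. Let $\rho$ be the character by which $G_K$ acts on $\gamma$ modulo $\varpi$.

For large $n$, the group $\Delta$ embeds in $\mathrm{Gal}(F_n/K)$, and the component of $\bar c$ over $F_n^\Delta$ is the corestriction of $u_{\mathfrak n\mathfrak p^n}\otimes\gamma$. Restricting back to $F_n$ gives
$$\sum_{\delta\in\Delta}\delta(u_{\mathfrak n\mathfrak p^n})\otimes\rho(\delta)=0\qquad\text{in }F_n^\times\otimes k. \tag{6}$$
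The same relation holds for every Galois conjugate of $u_{\mathfrak n\mathfrak p^n}$ over $K$.

### Step 1. An identity of power series

Fix a CM pair $(E,P)$ of modulus $\mathfrak n$ over $K(\mathfrak n)$. Let $\Phi$ be the completion of the maximal unramified extension of $K_{\mathfrak p}$, with residue field $\kappa=\overline{\mathbb F}_p$. It contains $K(\mathfrak n)$.

All the conjugates $E^\delta$ have good reduction over $\Phi$, since they have potentially good reduction and rational $m$-torsion. All homomorphisms between them are defined over $\Phi$.

Each $\delta\in\Delta$ induces an $O_{K,\mathfrak p}$-linear isomorphism $T_{\mathfrak p}E\to T_{\mathfrak p}E^\delta$. It is given by a generator
$$j_\delta\in\mathrm{Hom}(E,E^\delta)\otimes_{O_K}O_{K,\mathfrak p}.$$
This generator also defines an isomorphism of formal groups $j_\delta:\hat E\to\hat E^\delta$.

Let $Q_n$ generate $E[\mathfrak p^n]$. Then $\theta_E(P+Q_n)^{-1}$ is a conjugate of $u_{\mathfrak n\mathfrak p^n}$. Let $t$ be a parameter on $\hat E$, and put $t_n=t(Q_n)$. We have
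$$\delta\big(\theta_E(P+Q_n)\big)=g_\delta(t_n),\qquad\text{where } g_\delta(t)=\theta_{E^\delta}\big(P^\delta+j_\delta(t)\big).$$
Here $g_\delta\in O_\Phi[[t]]^\times$. Indeed, $P^\delta$ does not meet $E^\delta[\mathfrak a]$ modulo $\mathfrak p$, so $g_\delta$ is a constant times a unit series. The constant is a unit because $g_\delta(t_n)$ is one.

By Lubin–Tate theory, $t_n$ is a root of an Eisenstein polynomial over $O_\Phi$ of degree $e_n$, with $e_n\to\infty$. So $O_\Phi[t_n]$ is the ring of integers of $\Phi(t_n)\supset F_n$, and its reduction modulo $\mathfrak p$ is $\kappa[t]/(t^{e_n})$. The rule $g(t_n)\mapsto g'/g$ gives a well-defined homomorphism
$$O_\Phi[t_n]^\times\to\kappa[t]/(t^{e_n-1}).$$

The unit group is a direct summand of $\Phi(t_n)^\times$. So we may apply this homomorphism, extended $k$-linearly, to (6). Letting $n\to\infty$ gives
$$\sum_{\delta\in\Delta}\rho(\delta)\,d\log\bar g_\delta=0\qquad\text{in }\kappa[[t]]\,dt .$$

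Let $\bar E^\delta$ be the reduction of $E^\delta$. Choose nonzero invariant differentials $\eta_\delta$ on the curves $\bar E^\delta$ with $j_\delta^*\eta_\delta=\eta_1$. Define the rational function
$$f_\delta=\rho(\delta)\,\frac{d\log\bar\theta_{E^\delta}(P^\delta+\,\cdot\,)}{\eta_\delta}\qquad\text{on }\bar E^\delta .$$
Our identity becomes
$$\sum_{\delta\in\Delta}f_\delta\circ j_\delta=0\qquad\text{in }\kappa[[t]]. \tag{7}$$

### Step 2. The algebraic terms have a pole

Let $\Delta_0$ be the set of $\delta$ with $j_\delta\in\mathrm{Hom}(E,E^\delta)\otimes\mathbb Q$.

For $\delta\in\Delta_0$, the quasi-isogeny $j_\delta$ is an isomorphism. To see this, attach to an $O_K$-linear quasi-isogeny $j$ the fractional ideal $\{a\in K:aj\text{ is a homomorphism}\}$. This ideal is multiplicative under composition and unchanged by conjugation over $K$. It is trivial exactly when $j$ is an isomorphism. If $\delta$ has order $b$, then the composite
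$$\delta^{b-1}(j_\delta)\circ\dots\circ\delta(j_\delta)\circ j_\delta$$
acts on $T_{\mathfrak p}E$ as $\delta^b=1$, so it is the identity. The ideal of $j_\delta$ thus has trivial $b$-th power, and is itself trivial.

For $\delta\in\Delta_0$, put $P_\delta=j_\delta^{-1}(P^\delta)\in E[\mathfrak n]$. If $P_\delta=P$, then $j_\delta$ identifies the pair $(E,P+Q_n)$ with its $\delta$-conjugate for every $n$. This forces $\delta=1$.

The poles of the rational function $f_\delta\circ j_\delta$ lie in $-P_\delta+\bar E[\mathfrak a]$. Reduction is injective on $E[\mathfrak n\mathfrak a]$. So for $\delta\ne1$, this set is disjoint from $-P+\bar E[\mathfrak a]$.

On the other hand, $f_1$ has a pole at $-P+A$ for each nonzero $A\in\bar E[\mathfrak a]$, because $\bar\theta_E$ has a simple pole at $A$. Therefore
$$f=\sum_{\delta\in\Delta_0}f_\delta\circ j_\delta$$
is a rational function on $\bar E$ that has a pole.

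### Step 3. The other terms cannot cancel it

Let $Z$ be the Zariski closure of the image of
$$(j_\delta)_\delta:\operatorname{Spec}\kappa[[t]]\to\prod_{\delta\in\Delta}\bar E^\delta .$$
It is integral. The map $\kappa[[t]]\otimes_\kappa\kappa[[t']]\to\kappa[[t,t']]$ is injective, so the image of $\operatorname{Spec}\kappa[[t,t']]$ is dense in $Z\times Z$. Since the $j_\delta$ are homomorphisms, $Z$ is closed under subtraction. Thus $Z$ is an abelian subvariety.

Each projection $\pi_\delta:Z\to\bar E^\delta$ is surjective. Let $Z_\delta$ be the reduced identity component of its kernel. By (7),
$$f\circ\pi_1+\sum_{\delta\notin\Delta_0}f_\delta\circ\pi_\delta=0\qquad\text{in }\kappa(Z).$$

The first term has a pole along a translate of $Z_1$. The poles of $f_\delta\circ\pi_\delta$ lie along translates of $Z_\delta$. Hence $Z_\delta=Z_1$ for some $\delta\notin\Delta_0$.

Then $\pi_1$ and $\pi_\delta$ both factor through isogenies from the elliptic curve $Z/Z_1$. So there are an integer $b\ne0$ and an isogeny $\beta:\bar E\to\bar E^\delta$ with $b\pi_\delta=\beta\pi_1$. On formal groups over $\kappa$, this says $bj_\delta=\beta$. In particular, $\beta$ commutes with $O_K$.

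The field $K$ is its own centralizer in $\mathrm{End}(\bar E)\otimes\mathbb Q$, also in the supersingular case. So the $K$-linear elements of $\mathrm{Hom}(\bar E,\bar E^\delta)\otimes\mathbb Q$ form a line over $K$, namely the reduction of $\mathrm{Hom}(E,E^\delta)\otimes\mathbb Q$. Moreover, the rank one module $\mathrm{Hom}(E,E^\delta)\otimes_{O_K}O_{K,\mathfrak p}$ injects into the homomorphisms of the reduced formal groups, because these have finite height.

It follows that $j_\delta\in\mathrm{Hom}(E,E^\delta)\otimes\mathbb Q$, that is, $\delta\in\Delta_0$. This is a contradiction. So $\bar c\neq0$, and Theorem B follows from §2. ∎

## 6. Elliptic curves and the proof of Theorem C

Let $E/\mathbb Q$ be an elliptic curve. Let $\mathcal X$ and $\mathcal X_0$ be the Pontryagin duals of its $p^\infty$-Selmer group and its fine Selmer group over $\mathbb Q_{\rm cyc}$.

### 6.1. Fine Selmer groups

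The following gives new cases of Conjecture A of Coates and Sujatha [CS].

**Proposition 6.1.** *The module $\mathcal X_0$ is finitely generated over $\mathbb Z_p$ in each of these cases:*

1. *$p\in\{2,3\}$ and $E$ has complex multiplication;*
2. *$p=2$ and $E$ has negative discriminant;*
3. *$p=3$, and $G_{\mathbb Q}\to\mathrm{Aut}(E[3])$ is irreducible but not surjective.*

*Proof.* In each case $K(E[p])/K$ is abelian for some imaginary quadratic field $K$. In case 1, take the CM field. In case 2, take $\mathbb Q(\sqrt{\mathrm{disc}\,E})$.

In case 3, the image does not contain $\mathrm{SL}_2(\mathbb F_3)$, because the determinant is surjective. Being irreducible, the image then has order prime to $3$. So it lies in a Sylow $2$-subgroup, the normalizer of $\mathbb F_9^\times$. Complex conjugation has eigenvalues $1$ and $-1$, so it is not in $\mathbb F_9^\times$. Take $K$ to be the fixed field of the preimage of $\mathbb F_9^\times$.

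By §4, the module $E[p]\otimes k$ is good for $K_{\rm cyc}$. So $\mathbf H^2(T_pE)$ is finitely generated over $\mathbb Z_p$. By Poitou–Tate duality, it contains the dual fine Selmer group over $K_{\rm cyc}$. Finally, restriction from $\mathbb Q_{\rm cyc}$ to $K_{\rm cyc}$ has finite kernel on fine Selmer groups. ∎

From now on, $p=3$ and $E$ is as in Theorem C. Let $N$ be its conductor and $f_E$ its newform.

### 6.2. The analytic μ-invariant

Let $\Omega_E$ be the real Néron period, and put
$$[r]=\Omega_E^{-1}\,\mathrm{Re}\int_{i\infty}^r2\pi i f_E(\tau)\,d\tau .$$
The Manin constant is prime to $3$ because $9\nmid N$ [Ma], and $E$ has no rational $3$-isogeny. Hence
$$\pi:\Gamma_0(N)\to\mathbb F_3,\qquad\pi(\delta)=[\delta0]-[0]\bmod3,$$
is a nonzero homomorphism. Irreducibility of $E[3]$ also implies $[r]\in\mathbb Z_{(3)}$ for all $r$ [GV, §3], [Wu].

Let $\alpha$ be the unit root of Frobenius in the good case, and let $\alpha=a_3(E)$ in the multiplicative case. The $3$-adic $L$-function $\mathcal L_E$ is the pushforward to $\mathbb Z_3^\times/\{\pm1\}$ of an even measure [MTT]. For $3\nmid a$ and $n\ge1$, this measure gives $a+3^n\mathbb Z_3$ the mass
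$$\begin{cases}\alpha^{-n}[a/3^n]-\alpha^{-n-1}[a/3^{n-1}]&\text{in the good case},\\ \alpha^{-n}[a/3^n]&\text{in the multiplicative case}.\end{cases}$$

Suppose that $3$ divides $\mathcal L_E$. Since the measure is even, all these masses vanish modulo $3$.

*Good reduction.* We get $[a/3^n]\equiv\alpha^{-n}[0]$. The total mass is $(1-\alpha^{-1})^2[0]$, so either $\alpha\equiv1$ or $[0]\equiv0$. In both cases, $\Pi(r)=[r]\bmod3$ is constant on $\mathbb Z[1/3]$.

*Multiplicative reduction.* Let $\mathbf 1$ be the indicator function of $\mathbb Z_{(3)}\subset\mathbb P^1(\mathbb Q)$. It is $\Gamma_0(N)$-invariant because $3\mid N$. The function $\Pi(r)=[r]-[0]\,\mathbf 1(r)\bmod3$ vanishes on $\mathbb Z[1/3]$.

In both cases $\Pi(\delta r)=\Pi(r)+\pi(\delta)$ for $\delta\in\Gamma_0(N)$. Apply Lemma 3.1 to the relation $\Pi(r)=\Pi(r')$. It shows that $\pi$ vanishes on $\Gamma_1(N)$, so $\pi$ factors through $(\mathbb Z/N)^\times$.

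For $\ell\nmid3N$, the operator $T_\ell$ acts on such homomorphisms by $\ell+1$. Since $\pi\ne0$, we get $a_\ell(E)\equiv\ell+1\pmod3$ for all these $\ell$. This contradicts the irreducibility of $E[3]$. Hence $\mu(\mathcal L_E)=0$.

### 6.3. The algebraic μ-invariant

Let $\Lambda=\mathbb Z_3[[\mathrm{Gal}(\mathbb Q_{\rm cyc}/\mathbb Q)]]$, and let $D=\Lambda_{(3)}$, a discrete valuation ring. Let $\mathbf H^1$ be the global Iwasawa cohomology of $T_3E$ over $\mathbb Q_{\rm cyc}$. Let $\mathbf H^1_s$ be the local Iwasawa cohomology at $3$ modulo its finite part.

We use the following results of Kato [Ka, Thms. 12.4–12.6], together with the Coleman map of [Ru, §III.5]. See also [Wu].

1. The module $\mathbf H^1$ is torsion-free of rank one. There is an exact sequence $\mathbf H^1\to\mathbf H^1_s\to\mathcal X\to\mathcal X_0\to0$, and an injective $\Lambda$-linear map $\mathrm{Col}:\mathbf H^1_s\to\Lambda$.
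2. Kato's zeta element $z_E$ lies in $\mathbf H^1\otimes D$, and $\mathrm{Col}(z_E)=\mathcal L_E$ up to a unit. This uses that all stable lattices are homothetic, which follows from the irreducibility of $E[3]$.
3. If $G_{\mathbb Q}\to\mathrm{GL}_2(\mathbb Z_3)$ is surjective, then $\mathrm{length}_D(\mathcal X_0\otimes D)\le\mathrm{length}_D\big((\mathbf H^1\otimes D)/Dz_E\big)$.

By §6.2, $\mathcal L_E\in D^\times$. So $z_E$ generates $\mathbf H^1\otimes D$, and its image generates $\mathbf H^1_s\otimes D$. Therefore $\mathcal X\otimes D\cong\mathcal X_0\otimes D$.

If the mod $3$ representation is not surjective, this module vanishes by Proposition 6.1. Otherwise, by result 3, it suffices to show that the $3$-adic representation is surjective.

The kernel of the map from the mod $9$ image to the mod $3$ image is a $\mathrm{GL}_2(\mathbb F_3)$-submodule
$$\mathfrak h\subset M_2(\mathbb F_3)=\mathbb F_3\oplus\mathfrak{sl}_2(\mathbb F_3).$$
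By our hypothesis on the reduction, the image of inertia at $3$ contains a matrix $\sigma=\left(\begin{smallmatrix}4&b\\0&1\end{smallmatrix}\right)$. If $3\mid b$, then $\sigma$ gives a non-scalar element of $\mathfrak h$. If $3\nmid b$, then $\sigma^3$ does. Since $\mathfrak{sl}_2(\mathbb F_3)$ is irreducible, $\mathfrak h\supset\mathfrak{sl}_2(\mathbb F_3)$.

If equality held, the determinant modulo $9$ would factor through $\mathrm{GL}_2(\mathbb F_3)$. That determinant has image of order $6$, while the abelianization of $\mathrm{GL}_2(\mathbb F_3)$ has order $2$. So $\mathfrak h=M_2(\mathbb F_3)$. Since $1+9M_2(\mathbb Z_3)$ is the Frattini subgroup of $1+3M_2(\mathbb Z_3)$, the $3$-adic representation is surjective.

Hence $\mathcal X\otimes D=0$, which proves Theorem C. ∎
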